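\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sing}{sing}

\begin{document}

\title[Smooth convergence of $p$-capacitary potentials]{Smooth convergence of $p$-capacitary potentials and partial regularity of the (anisotropic) inverse mean curvature flow in all dimensions}
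\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Moser's approximation of the weak inverse mean curvature flow by $p$-harmonic functions converges smoothly on almost every level set, outside a small singular set. This holds in every dimension $N$, on Riemannian manifolds and for smooth uniformly elliptic anisotropies in $\R^N$. It follows from two local theorems. First, outside a set of times of Hausdorff dimension at most $1/2$, a weak solution is smooth and has non-vanishing gradient near every point at which its level set is $C^1$. In the Riemannian case the remaining points of the level set have dimension at most $N-8$. Second, wherever the limit is smooth and has non-vanishing gradient, the approximations converge with all their derivatives as $p\searrow1$. Neither star-shapedness nor compactness of the level sets is assumed.
\end{abstract}

\maketitle

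\section{Introduction and statement of main results}

\subsection{Moser's approximation}
Let $N\ge2$, let $F$ be a norm on $\R^N$, and let $\Omega^e$ be the exterior of a bounded Lipschitz domain $\Omega$. For $1<p<N$, the $p$-capacitary potential $u_p$ is the anisotropic $p$-harmonic function in $\Omega^e$ that equals $1$ on $\partial\Omega$ and vanishes at infinity. The function $v_p=(1-p)\log u_p$ solves
\begin{equation}\label{eq:p}
\dv\big(F^{p-1}(Dv)\,F_\xi(Dv)\big)=F^p(Dv).
\end{equation}
For $p=1$ this becomes the level set equation of the anisotropic inverse mean curvature flow (IMCF),
\begin{equation}\label{eq:1}
\dv F_\xi(Dv)=F(Dv).
\end{equation}
Moser \cite{Mo} discovered that, for the Euclidean norm, $v_p$ converges as $p\searrow1$ to the weak solution of Huisken and Ilmanen \cite{HI1}. His method was extended to manifolds in \cite{KN} and to smooth anisotropies in \cite{DGX}. Cabezas-Rivas, Moll and Solera \cite{CMS} carried it out for every norm and every Lipschitz domain, with convergence in $L^q_{\rm loc}$ for $q<\frac N{N-1}$.

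Two questions are left by these constructions: to what extent is the limit a classical flow, and do the level sets of the potentials, with their curvatures, converge to it? In both, the obstacle is that the equations degenerate where the gradient vanishes. Our main result answers them for smooth anisotropies.

\begin{theorem}[Smooth convergence of the potentials]\label{thm:main}
Assume that $F\in C^\infty(\R^N\setminus\{0\})$ and that $F^2$ has positive definite Hessian. Let $v=\lim_{p\searrow1}v_p$ be the weak solution of \eqref{eq:1} starting from $\Omega$. There are an open set $\cR\subset\Omega^e$ and a set $\cT\subset\R$ of Hausdorff dimension at most $1/2$ with the following properties.
\begin{enumerate}
\item[(a)] $v\in C^\infty(\cR)$, $Dv\ne0$ in $\cR$, and $Dv=0$ a.e.\ in $\Omega^e\setminus\cR$.
\item[(b)] For $t\notin\cT$, the set $\{v=t\}\setminus\cR$ is empty if $N\le3$ and $\mathcal H^{N-3}$-negligible if $N\geq4$. If $F$ is Euclidean, it is empty for $N\le7$ and has dimension at most $N-8$ for $N\geq 8$.
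\item[(c)] $v_p\to v$ in $C^\infty_{\rm loc}(\cR)$ as $p\searrow1$.
\end{enumerate}
\end{theorem}

In particular, on any compact subset of $\cR$ the potentials have no critical points for $p$ close to $1$, and their level sets converge smoothly to a classical solution of the flow.

\subsection{The local statements}
Theorem \ref{thm:main} combines two results which do not refer to the boundary value problem. We prove them in an open set $U\subset\R^N$, with $F=F(X,\xi)$ of either of the following types.
\begin{enumerate}
\item[(A)] $F=F(\xi)$ is a norm as in Theorem \ref{thm:main}.
\item[(R)] $F=|\xi|_g$, where $g$ is a smooth Riemannian metric with $\det g=1$.
\end{enumerate}
Every Riemannian manifold is covered by countably many charts of type (R), so both results hold on manifolds. Following \cite{HI1}, a locally Lipschitz function $u$ is a \emph{weak solution} of \eqref{eq:1} if
\begin{equation}\label{eq:weak}
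\int_K F(Du)+uF(Du)\le\int_K F(D\varphi)+\varphi F(Du)
\end{equation}
whenever $K\subset U$ is compact, $\varphi$ is locally Lipschitz and $\varphi=u$ outside $K$. We denote by $\cR$ the open set of points near which $u$ is smooth and $Du\neq0$. We write $E_t=\{u<t\}$, and $\sing E_t$ for the set of points at which the boundary of $E_t$ is not a $C^1$ hypersurface (see subsection \ref{ss:level}).

\begin{theorem}[Partial regularity]\label{thm:partial}
Let $u$ be a weak solution in $U$. There is a set $\cT\subset\R$ of Hausdorff dimension at most $1/2$ such that
\[\{u=t\}\setminus\cR=\sing E_t\qquad\text{for every }t\notin\cT.\]
\end{theorem}

Thus, at almost every time, the only singularities of the flow are those that already occur for minimizers of the perimeter.

\begin{theorem}[Convergence on the regular set]\label{thm:conv}
Let $v_p$, $p>1$, be solutions of \eqref{eq:p} in $U$ which are locally Lipschitz, uniformly in $p$, and which converge locally uniformly to a weak solution $u$ as $p\searrow1$. Then $v_p\to u$ in $C^\infty_{\rm loc}(\cR)$.
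\end{theorem}

The set $\cT$ may be uncountable, and the results fail for crystalline norms; see section \ref{sec:ex}. We do not claim that the exponent $1/2$ is optimal.

\subsection{Earlier work}
The level sets of weak solutions are $C^{1,\alpha}$ outside a small singular set \cite{HI1}, and $C^{1,1}$ in the Riemannian case for $N\le7$ \cite{He}. Huisken and Ilmanen \cite{HI2} proved that the flow in $\R^N$ is smooth once a level set is strictly star-shaped, hence for large times. This was extended to other ambient spaces in \cite{LW,SZ,HW}, and to smooth anisotropies by Gao, Wei and Zhou \cite{GWZ2}. These arguments bound the speed on a closed star-shaped hypersurface. They do not localize, and they do not apply before the flow becomes star-shaped. As for the approximation, the strongest result known to us is that of Benatti, Pluda and Pozzetta \cite{BPP}, who prove convergence in $W^{1,q}_{\rm loc}$ in the Riemannian case and treat the level sets as curvature varifolds.

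\subsection{Ideas of the proofs}
Written for graphs $z=h(x,t)$, the flow reads $h_t\,\sH[h]=1$, where $\sH$ is a multiple of the mean curvature. Since $s\mapsto1/s$ is strictly convex, the average of two solutions moving with different speeds is a strict supersolution, up to errors of second order. We apply this to two time translates of the same solution. It shows that a Lipschitz bound in time which holds up to an additive error also holds, with a slightly larger constant, up to a much smaller error. Iterating removes the error. The tripling of variables goes back to Korevaar \cite{Ko} and Ishii and Lions \cite{IL}, and the iteration is in the spirit of Caffarelli's $\eps$-monotonicity \cite{Ca}.

Theorem \ref{thm:conv} follows Savin's scheme of improvement of flatness \cite{Sa} (see \cite{YW} for parabolic equations). Here \eqref{eq:p} behaves like a parabolic equation above the scale $\sqrt{p-1}$ and like an elliptic one below it, so the estimates must be uniform in $p$. We obtain them by the reflection method of \cite{IL}, again with the help of strict convexity.

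\subsection{Structure of the paper}
Section \ref{sec:back} collects the background. Section \ref{sec:speed} contains the local estimates behind Theorem \ref{thm:partial}, which is proved in section \ref{sec:partial}. In section \ref{sec:flat} we establish the improvement of flatness for \eqref{eq:p}, and in section \ref{sec:conv} we prove Theorems \ref{thm:conv} and \ref{thm:main}. Section \ref{sec:ex} gives two examples.

\section{Background material: the equations and their level sets}\label{sec:back}

\subsection{The operators}
Throughout, $\eps=p-1$, and we often omit the argument $X$ of $F$. For $\xi\ne0$ and $\eps\geq0$ let
\[A_\eps=FF_{\xi\xi}+\eps F_\xi\otimes F_\xi,\qquad b_\eps=F\tr F_{X\xi}+\eps F_X\cdot F_\xi,\]
and
\[\cQ_\eps[w]=\tr\big(A_\eps(X,Dw)D^2w\big)+b_\eps(X,Dw)-F^2(X,Dw).\]
In the variable $\xi$, the matrix $A_\eps$ is $0$-homogeneous and $b_\eps$ is $1$-homogeneous. The matrix $A_0$ is non-negative with kernel $\R\xi$, so its square root $S=S(X,\xi)$ is smooth and $S\xi=0$. For $\eps>0$, a solution $v$ of \eqref{eq:p} is $C^1$, because $e^{-v/\eps}$ is $p$-harmonic \cite{To}. Where $Dv\ne0$ it is smooth and $\cQ_\eps[v]=0$. For $\eps=0$ we have the following substitute, whose proof is adapted from \cite[Theorem 2.2]{HI1}.

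\begin{lemma}\label{lem:visc}
Let $u$ be a weak solution, $w\in C^2$ and $Dw(X_0)\ne0$. If $u-w$ has a local maximum (respectively, minimum) at $X_0$, then $\cQ_0[w](X_0)\ge0$ (respectively, $\le0$).
\end{lemma}

\begin{proof}
We may assume that the extremum is strict and equal to $0$. Let $V=F_\xi(Dw)$. Then $\cQ_0[w]=F(Dw)(\dv V-F(Dw))$ and $F(Du)\ge F(Dw)+V\cdot D(u-w)$.

At a maximum, put $f=(u-w+\delta)_+$ near $X_0$, with $\delta$ small. Taking $\varphi=u-f$ in \eqref{eq:weak} gives
\[0\ge\int_{\{f>0\}}\big(F(Du)-F(Dw)+fF(Du)\big)\ge\int f\Big(F(Dw)-\big(1+\tfrac f2\big)\dv V\Big).\]
As $\delta\to0$ we get $\dv V\ge F(Dw)$ at $X_0$.

At a minimum, put $f=(w-u+\delta)_+$ and take $\varphi=u+(f-\sigma)_+$ with $0\le\sigma<\delta$. This gives
\[\int_{\{f>\sigma\}}\big(F(Du)-F(Dw)\big)\le\int(f-\sigma)_+F(Du).\]
For $\sigma=0$ it implies $\int f\dv V\le\int fF(Du)$. Integration in $\sigma$ yields $(1-\frac\delta2)\int fF(Du)\le\int fF(Dw)$. As $\delta\to0$ we get $\dv V\le F(Dw)$ at $X_0$.
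\end{proof}

\subsection{Sublevel sets}\label{ss:level}
Let $P_F$ be the anisotropic perimeter and $\partial E$ the support of the perimeter measure of $E$. A point of $\partial E$ is \emph{regular} if, near it, $E$ agrees a.e.\ with the subgraph of a $C^1$ function. The other points of $\partial E$ form $\sing E$. We use the following known facts about a weak solution $u$.

\begin{enumerate}
\item[(L1)] The sets $\{u<t\}$ and $\{u\le t\}$ minimize $P_F(E)-\int_EF(Du)$ under compactly supported perturbations \cite[\S1]{HI1}, \cite[\S3]{DGX}. Hence they are almost minimizers of $P_F$, with local constants independent of $t$.
\item[(L2)] An almost minimizer $E$ and its complement each fill a fixed fraction of every small ball centred on $\partial E$. If almost minimizers $E_j$ with uniform constants converge in $L^1_{\rm loc}$ to $E$, and $X_0$ is regular for $E$, then in a fixed cylinder about $X_0$ and for large $j$ the $E_j$ are subgraphs. The corresponding functions are bounded in $C^{1,\alpha_0}$ for some $\alpha_0>0$ and converge in $C^1$ \cite{Bo,DS,DM}.
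\item[(L3)] The set $\sing E_t$ is empty for $N\le3$ and $\mathcal H^{N-3}$-negligible for $N\geq4$ (by \cite{SSA} and the usual blow-up argument). In case (R) it is empty for $N\le7$ and has dimension at most $N-8$ for $N\ge8$ \cite[\S1]{HI1}.
\end{enumerate}

\subsection{The flow of graphs}
Write $X=(x,z)\in\R^{N-1}\times\R$ and $\cA(x,z,q)=F(X,(-q,1))$. The perimeter of the subgraph of $h$ is the integral of $\cA[h]=\cA(x,h,Dh)$. For functions of $(x,t)$, the symbol $D$ refers to the variable $x$ only. Set
\[\sH[h]=\frac{-\dv\cA_q[h]+\cA_z[h]}{\cA[h]}=-\tr\big(a\,D^2h\big)+b,\]
where $a=\cA_{qq}/\cA>0$ and $b$ are smooth functions of $(x,h,Dh)$. If $\psi_t>0$ and $w$ is defined by $w(x,\psi(x,t))=t$, then
\begin{equation}\label{eq:hodo}
\cQ_0[w]=\frac{\cA^2}{\psi_t}\Big(\sH[\psi]-\frac1{\psi_t}\Big).
\end{equation}

\begin{lemma}\label{lem:graph}
Let $u$ be a weak solution with $|\{u=0\}|=0$. Then $\{u=0\}=\partial E_0$. If the origin is a regular point of $\partial E_0$, then, after a rotation, there are a small cylinder $B_{2\rho_0}\times(-\rho_1,\rho_1)$, numbers $T_0,L>0$ and functions $h^\pm:B_{2\rho_0}\times[-T_0,T_0]\to(-\rho_1,\rho_1)$ such that:
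\begin{enumerate}
\item[(a)] in the cylinder, $\{u<t\}=\{z<h^-(x,t)\}$ and $\{u>t\}=\{z>h^+(x,t)\}$;
\item[(b)] $|Dh^\pm|\le1$, and for each $\alpha<1$ the functions $h^\pm(\cdot,t)$ are bounded in $C^{1,\alpha}$ uniformly in $t$;
\item[(c)] $h^+$ is upper and $h^-$ is lower semicontinuous, $h^-\le h^+$, and $h^-(x,t)-h^+(x,s)\ge(t-s)/L$ for $s<t$;
\item[(d)] if $\psi\in C^2$ touches $h^+$ from above at an interior point, then $\psi_t\ge1/L$ and $\psi_t\sH[\psi]\le1$ there; if it touches $h^-$ from below, then $\psi_t\ge1/L$ and $\psi_t\sH[\psi]\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly $\partial E_0\subset\{u=0\}$. Suppose that $u(X_0)=0$ and $|E_0\cap B_{2r}(X_0)|=0$. Then $|E_t\cap B_{2r}(X_0)|\to0$ as $t\searrow0$, and the density estimates force $|E_t\cap B_r(X_0)|=0$ for small $t>0$. This is impossible, since $E_t$ is open and contains $X_0$. Using $\{u>t\}$ with $t\nearrow0$, we exclude in the same way that $E_0$ has full measure near $X_0$.

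As $t\to0$, both $\{u<t\}$ and $\{u\le t\}$ converge to $E_0$ in $L^1_{\rm loc}$. By (L2) they agree a.e.\ with subgraphs of functions $h^-(\cdot,t)$ and $h^+(\cdot,t)$ with small gradient. By (L1), $\sH[h^\pm(\cdot,t)]$ is bounded in the weak sense. Interior $W^{2,q}$ estimates then give (b) on a smaller ball.

The open set $\{u<t\}$ is contained in $\{z<h^-(x,t)\}$. Conversely, $h^-(\cdot,s)\to h^-(\cdot,t)$ uniformly as $s\nearrow t$. So $z<h^-(x,t)$ implies $z<h^-(x,s)$, and hence $u(x,z)\le s$, for some $s<t$. The argument for $h^+$ is the same. This proves (a), and (c) follows with $L$ the Lipschitz constant of $u$.

In (d), the bound $\psi_t\ge1/L$ follows from (c). Define $w$ by $w(x,\psi(x,t))=t$. Since $h^-(x,u)\le z\le h^+(x,u)$, the function $w$ touches $u$ from below in the first case and from above in the second. We conclude by Lemma \ref{lem:visc} and \eqref{eq:hodo}.
\end{proof}

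\section{A local bound for the speed}\label{sec:speed}

In this section $h^\pm$ are as in Lemma \ref{lem:graph} and $0<T\le T_0$. Constants do not depend on $T$.

\subsection{From volume to displacement}

\begin{lemma}\label{lem:displ}
Let $f=h^+(\cdot,T)-h^-(\cdot,-T)$. For $|x_0|\le\rho_0$ and $r<\rho_0/2$,
\[f(x_0)\le C\Big(r^{1-N}\int_{B_r(x_0)}f+r\sqrt T\Big).\]
\end{lemma}

\begin{proof}
Write $h_1=h^+(\cdot,T)$ and $h_0=h^-(\cdot,-T)$. Let $\varphi$ be Lipschitz with compact support and $0\le\varphi\le f$. We have $|u|\le T$ between the graphs of $h_1-\varphi$ and $h_1$. By the coarea formula and Lemma \ref{lem:graph} (b), the integral of $F(Du)$ over this region is at most $CT|\{\varphi>0\}|$. So (L1) gives
\[\int\cA[h_1]\le\int\cA[h_1-\varphi]+CT|\{\varphi>0\}|,\qquad\int\cA[h_0]\le\int\cA[h_0+\varphi].\]
We add these inequalities and expand. As $\cA_{qq}$ and $\cA_{qz}$ are bounded and $|\cA_{zz}|\le C(1+|q|)$, we obtain
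\[\int\big(\cA_q[h_1]-\cA_q[h_0]\big)\cdot D\varphi+\big(\cA_z[h_1]-\cA_z[h_0]\big)\varphi\le C\int\big(|D\varphi|^2+\varphi^2\big)+CT|\{\varphi>0\}|.\]
Moreover, $(\cA_q[h_1]-\cA_q[h_0])\cdot Df\ge c|Df|^2-Cf|Df|$. Take $\varphi=\vartheta\zeta^2(f-k)_+$, where $k\ge0$, $\zeta$ is a cutoff function and $\vartheta>0$ is a small fixed constant. Young's inequality gives
\[\int\zeta^2|D(f-k)_+|^2\le C\int(f-k)_+^2\big(|D\zeta|^2+\zeta^2\big)+C(T+k^2)\,\big|\{f>k,\ \zeta>0\}\big|.\]
So $f$ belongs to a De Giorgi class, and the claim is the local maximum estimate for such classes \cite[Theorems 7.2 and 7.3]{Gi}.
\end{proof}

\subsection{Decay of the Lipschitz defect}
For $K>0$ and $\tau\le1$, define
\[\cD(K,\tau)=\sup\big\{h^+(x,t)-h^-(x,s)-K(t-s):\ |x|\le\tau\rho_0,\ -\tau T\le s\le t\le\tau T\big\}.\]

\begin{lemma}\label{lem:defect}
For every $\beta\in(0,\frac14]$ there is $c_*>0$ with the following property. Let $0<\gamma\le\frac14$, $\frac12+\gamma\le\tau\le1$, $K\ge1$ and $\delta>0$ satisfy
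\begin{equation}\label{eq:small}
K\delta^{1-2\beta}\le c_*\gamma^4,\qquad\delta\le c_*\gamma^3KT.
\end{equation}
If $\cD(K,\tau)\le\delta$, then $\cD\big((1+2\gamma)K,\tau-\gamma\big)\le2^{-8}\delta$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails. Below, $C$ and $c$ are independent of $K,\gamma,\delta,T$ and $c_*$.

{\bf Step 1: The auxiliary function.} Put $\lambda_1=\lambda=2^{-11}$, $\lambda_2=1-\lambda$, and $K_i=(1+i\gamma)K$ for $i=1,2$. A bar denotes the average with weights $\lambda_1,\lambda_2$; for instance, $\bar y=\lambda_1y_1+\lambda_2y_2$.

Let $\alpha=\frac{1-\beta}{1+\beta}$, and let $M$ bound the $C^{\alpha}$ seminorms of the functions $Dh^\pm(\cdot,t)$. By Young's inequality we can choose $\mu=c\,\delta^\beta\le1$ so that
\begin{equation}\label{eq:young}
Md^{1+\alpha}\le\lambda\delta+\frac{d^2}{4\mu}\qquad\text{for all }d\ge0.
\end{equation}
Let $\tau_0=\lambda\delta/K_2$. Let $\Psi$ be smooth and convex, with $\Psi(s)=s$ for $s\ge0$ and $\Psi$ constant for $s\le-\tau_0$. Then $0\le\Psi'\le1$ and $\Psi\ge-\tau_0$. Finally, take a smooth $\chi(x,t)\ge0$ which vanishes when $|x|\le(\tau-\gamma)\rho_0$ and $|t|\le(\tau-\gamma)T$, and which is at least $2\delta$ when $|x|\ge(\tau-\frac\gamma2)\rho_0$ or $|t|\ge(\tau-\frac\gamma2)T$. We may require
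\[|D\chi|\le\frac{C\delta}\gamma,\qquad|D^2\chi|\le\frac{C\delta}{\gamma^2},\qquad|\chi_t|\le\frac{C\delta}{\gamma T}.\]
For three points $(x,t),(y_1,s_1),(y_2,s_2)$ of $\overline B_{\tau\rho_0}\times[-\tau T,\tau T]$, define
\[\Phi=h^+(x,t)-\sum_{i=1}^2\lambda_i\big(h^-(y_i,s_i)+K_i\Psi(t-s_i)\big)-\frac{|x-\bar y|^2}{2\lambda\delta}-\frac{|y_1-y_2|^2}{2\mu}-\chi(x,t).\]
This function is upper semicontinuous. Choose $x,t$ and $s_2$ that violate the conclusion, and take $y_1=y_2=x$ and $s_1=t$. This shows that $\max\Phi>\lambda_22^{-8}\delta>4\lambda\delta$. From now on we work at a maximum point.

{\bf Step 2: Location of the maximum.} Let $g=h^+(\cdot,t)$, $d=|y_1-y_2|$ and
\[I_i=g(y_i)-h^-(y_i,s_i)-K_i\Psi(t-s_i).\]
By Lemma \ref{lem:graph} (b),
\begin{equation}\label{eq:slice}
\Big|g(x)-\sum\lambda_ig(y_i)\Big|\le|x-\bar y|+Md^{1+\alpha}.
\end{equation}
Together with \eqref{eq:young}, this gives
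\[4\lambda\delta<\Phi\le2\lambda\delta+\bar I-\frac{|x-\bar y|^2}{4\lambda\delta}-\frac{d^2}{4\mu}-\chi.\]
If $s_i\le t$, then $I_i\le\delta-\gamma K(t-s_i)$ by hypothesis. If $s_i>t$, then $I_i\le K_i\tau_0\le\lambda\delta$. It follows that $s_2\le t$ and
\begin{equation}\label{eq:loc}
\chi<2\delta,\quad|x-\bar y|\le C\delta,\quad d^2\le C\mu\delta,\quad I_i\ge-C\delta,\quad t-s_i\le\frac{C\delta}{\gamma K}.
\end{equation}
Also $s_1\le t+\tau_0$, since otherwise decreasing $s_1$ would increase $\Phi$. By \eqref{eq:small}, all three points are interior if $c_*$ is small.

Let $z_0=g(x)$ and $z_i=h^-(y_i,s_i)$. By \eqref{eq:loc} and the hypothesis, $|g(y_i)-z_i|\le C\delta/\gamma$. Using \eqref{eq:young} and \eqref{eq:slice} again,
\begin{equation}\label{eq:heights}
|z_0-\bar z|\le C\delta/\gamma,\qquad|z_1-z_2|\le d+C\delta/\gamma.
\end{equation}

{\bf Step 3: The differential inequalities.} The slices are $C^1$, so we can differentiate $\Phi$ in the space variables. The gradients $q_0=Dh^+(x,t)$ and $q_i=Dh^-(y_i,s_i)$ satisfy
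\[q_0=\bar q+D\chi,\qquad|q_1-q_2|=\frac d{\lambda_1\lambda_2\mu}\le C\sqrt{\delta/\mu}.\]
Put $J_0=(x,z_0,q_0)$ and $J_i=(y_i,z_i,q_i)$. By \eqref{eq:small}, \eqref{eq:loc} and \eqref{eq:heights}, $|J_0-\bar J|\le C\delta/\gamma$ and $|J_1-J_2|^2\le C\delta/\mu$. Therefore, if $k$ is either $b$ or $\sigma=a^{1/2}$, and $k_j=k(J_j)$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
|k_0-\bar k|\le C\delta\Big(\frac1\gamma+\frac1\mu\Big),\qquad|k_1-k_2|^2\le\frac{C\delta}\mu.
\end{equation}

We apply the theorem on sums \cite[Theorem 3.2]{CIL} to $h^+$, $-\lambda_1h^-$ and $-\lambda_2h^-$, as functions of space and time. It provides a limiting superjet of $h^+$ and two limiting subjets of $h^-$. Their time derivatives are
\[\phi_2=K_2,\qquad\phi_1=K_1\Psi'(t-s_1)\le K_1,\qquad\phi_0=\bar\phi+\chi_t.\]
Their spatial Hessians $Y_0,Y_1,Y_2$ satisfy, for all $\xi_0,\xi_1,\xi_2\in\R^{N-1}$,
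\[Y_0(\xi_0,\xi_0)-\sum\lambda_iY_i(\xi_i,\xi_i)\le\frac{|\xi_0-\bar\xi|^2}{\lambda\delta}+\frac{|\xi_1-\xi_2|^2}\mu+D^2\chi(\xi_0,\xi_0)+\kappa\sum_{j=0}^2|\xi_j|^2,\]
where $\kappa>0$ can be prescribed arbitrarily; we take $\kappa=\delta$. Choose $\xi_j=\sigma_je_l$ and sum over an orthonormal basis $(e_l)$. For $H_j=-\tr(a(J_j)Y_j)+b(J_j)$, we deduce from \eqref{eq:taylor} that
\[\bar H-H_0\le C\delta\big(\gamma^{-2}+\mu^{-2}\big)\le C\delta^{1-2\beta}\gamma^{-2}.\]

The inequalities of Lemma \ref{lem:graph} (d) pass to limiting jets. So all $\phi_j$ are positive, $H_0\le1/\phi_0$, and $H_i\ge1/\phi_i$ for $i=1,2$. On the other hand,
\[\frac{\lambda_1}{\phi_1}+\frac{\lambda_2}{\phi_2}-\frac1{\bar\phi}=\frac{\lambda_1\lambda_2(\phi_2-\phi_1)^2}{\phi_1\phi_2\bar\phi}\ge\frac{c\gamma^2}K.\]
Since $\bar\phi\ge K/2$ and $|\chi_t|\le Cc_*K$, we also have $1/\phi_0\le1/\bar\phi+C\delta/(\gamma TK^2)$. Altogether, by \eqref{eq:small},
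\[\frac{c\gamma^2}K\le\frac{C\delta^{1-2\beta}}{\gamma^2}+\frac{C\delta}{\gamma TK^2}\le\frac{Cc_*\gamma^2}K.\]
This is a contradiction for small $c_*$.
\end{proof}

\section{Partial regularity of weak solutions}\label{sec:partial}

\begin{proof}[Proof of Theorem \ref{thm:partial}]
{\bf Step 1: The exceptional times.} Exhaust $U$ by open sets $U_j\Subset U$, and let $m_j$ be the image under $u$ of Lebesgue measure on $U_j$. Let $\cT_j$ be the set of those $t$ such that, for every $\kappa>0$,
\[m_j([t-T,t+T])>T^{\frac12+\kappa}\qquad\text{for all sufficiently small }T>0.\]
By the density theorem \cite[Theorem 6.9]{Ma}, $\mathcal H^{\frac12+\kappa}(\cT_j)<\infty$ for every $\kappa>0$. Hence $\cT=\bigcup_j\cT_j$ has dimension at most $\frac12$.

Fix $t_0\notin\cT$; we may assume that $t_0=0$. Then $|\{u=0\}|=0$, so $\{u=0\}=\partial E_0$ by Lemma \ref{lem:graph}. The points of $\{u=0\}\cap\cR$ are obviously regular. It remains to show that a regular point, say the origin, belongs to $\cR$.

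{\bf Step 2: The speed is bounded.} Take $h^\pm$ from Lemma \ref{lem:graph}, in a cylinder contained in some $U_j$. Since $0\notin\cT_j$, there are $\kappa\in(0,\frac12)$ and arbitrarily small $T$ for which the function $f$ of Lemma \ref{lem:displ} satisfies $\int f\le T^{\frac12+\kappa}$. That lemma, with $r=T^{\kappa/N}$, gives
\[f\le\delta:=CT^{\frac12+\frac\kappa N}\qquad\text{in }\overline B_{\rho_0}.\]
In particular, $\cD(K,1)\le\delta$ for every $K>0$.

Choose $\beta\in(0,\frac14]$ with $(\frac12+\frac\kappa N)(2-2\beta)>1$. Set
\[\gamma_k=2^{-k-2},\qquad\delta_k=2^{-8k}\delta,\qquad K_0=\frac\delta{c_*\gamma_0^3T},\qquad K_{k+1}=(1+2\gamma_k)K_k.\]
Then $K_0\le K_k\le3K_0$. As $T\to0$, we have $K_0\to\infty$ and $K_0\delta^{1-2\beta}=C\delta^{2-2\beta}/T\to0$. Since $8(1-2\beta)\ge4$, we can fix $T$ so that $(K_k,\delta_k,\gamma_k)$ satisfies \eqref{eq:small} for all $k\geq0$. As $\sum\gamma_k=\frac12$, repeated application of Lemma \ref{lem:defect} yields $\cD(3K_0,\frac12)\le\delta_k$ for all $k$. Thus, near $(0,0)$, the functions $h^\pm$ coincide with a single function $h$, and
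\[\frac1L\le\frac{h(x,t)-h(x,s)}{t-s}\le3K_0.\]

{\bf Step 3: Smoothness.} By interpolation with Lemma \ref{lem:graph} (b), $Dh$ is H\"older continuous in $(x,t)$. Hence so are $\tilde a=a(x,h,Dh)$ and $\tilde b=b(x,h,Dh)$. Let $\Gamma$ be a smooth convex function on $\R$, with derivative between two positive constants, such that $\Gamma(s)=-1/s$ on a neighbourhood of $[-L,-\frac1{3K_0}]$. A function touching $h$ from either side has spatial gradient $Dh$ and time derivative in $[\frac1L,3K_0]$ at the contact point. So Lemma \ref{lem:graph} (d) says that $h$ is a viscosity solution of
\[h_t=\Gamma\big(\tr(\tilde aD^2h)-\tilde b\big).\]
This equation is uniformly parabolic and convex in $D^2h$, and it has H\"older coefficients. By the parabolic Evans--Krylov and Schauder theory for viscosity solutions \cite{LWa}, $D^2h$ and $h_t$ are locally H\"older continuous. Then $h_t\sH[h]=1$ holds classically, and linear Schauder estimates give $h\in C^\infty$. Since $h_t>0$ and $u(x,h(x,t))=t$, the origin belongs to $\cR$.
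\end{proof}

\section{Improvement of flatness for the approximating problems}\label{sec:flat}

In this section $v$ solves \eqref{eq:p} with $\eps=p-1>0$ and is $L$-Lipschitz near a point $X_0$, which ranges over a fixed compact subset of $U$. We normalize $X_0=0$ and $v(0)=0$.

A quadratic polynomial $P$ is \emph{admissible} if $P(0)=0$, $DP(0)\neq0$ and $\cQ_0[P](0)=0$. It is \emph{$\Lambda$-admissible} if also $\Lambda^{-1}\le|DP(0)|\le\Lambda$ and $|D^2P|\le\Lambda$. We write $\xi_0=DP(0)$, $f=F(0,\xi_0)$, and $x$ for the projection of $X$ onto $\xi_0^\perp$. Set
\[\cC_r(P)=\{X:\ |X|<r,\ |P(X)|<r^2\}.\]
We assume that $P$ is $\Lambda$-admissible and that
\begin{equation}\label{eq:flat}
|v-P|\le\ell:=\eta r^2\ \text{ in }\cC_r(P),\qquad r\le\eta^4,\qquad\eps\le r^2.
\end{equation}
Constants, including those in $O(\cdot)$, depend only on $F$, $L$, $\Lambda$ and the compact set.

\subsection{Equicontinuity along the level sets}

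\begin{lemma}\label{lem:equi}
For every $\delta\in(0,1)$ there is $\eta_\delta>0$ such that, if \eqref{eq:flat} holds with $\eta\le\eta_\delta$, then
\[|v(X)-v(Y)|\le C\ell\Big(\delta+\frac{|x-y|}{\delta r}\Big)\qquad\text{for all }X,Y\in\cC_{r/2}(P)\text{ with }P(X)=P(Y).\]
\end{lemma}

\begin{proof}
Let $M=C_1/\delta$, where $C_1$ is a large constant to be chosen, and let $\theta=M\eta$. We take $\eta$ so small that $M^2\eta\le\delta$. The other constants do not depend on $C_1$, $\delta$ or $\eta$.

{\bf Step 1: The auxiliary function.} For a scalar or vector $s$, let $\langle s\rangle$ be a smooth convex function of $s$ that equals $|s|$ for $|s|\ge\delta\ell$, with $|D^2\langle\cdot\rangle|\le C/(\delta\ell)$. Define
\[G(Z)=Z+\tfrac12\langle Z\rangle,\qquad\omega(s)=s-\tfrac18s^2,\]
\[\varOmega=M\ell\,\omega\big(\langle x-y\rangle/r\big),\qquad Z=P(X)-P(Y)+\varOmega.\]
Then $\frac12\le G'\le\frac32$ and $0\le G''\le C/(\delta\ell)$. The gradient $\varOmega'$ of $\varOmega$ in $X$ satisfies $|\varOmega'|\le M\eta r$, and $|D^2\varOmega|\le CM/(\delta r)$. Let $\zeta(X)=\ell\chi(|X|^2/r^2,P(X)/r^2)$, where $\chi\ge0$ is a fixed smooth function such that $\zeta=0$ in $\cC_{r/2}(P)$ and $\zeta\ge3\ell$ outside $\cC_{3r/4}(P)$. For $X,Y$ in the closure of $\cC_r(P)$, consider
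\[\Phi(X,Y)=v(X)-v(Y)-\theta\,(v-P)(Y)-G(Z)-\zeta(X).\]
It suffices to prove $\Phi\le C_0\delta\ell$ for a suitable constant $C_0$. Indeed, for $X,Y$ as in the statement this gives $v(X)-v(Y)\le\frac32\varOmega+C\delta\ell$.

Suppose that $\max\Phi>C_0\delta\ell$, and work at a maximum point. By \eqref{eq:flat}, $\Phi\le3\ell-\varOmega-\frac12|Z|-\zeta$. So $X\in\cC_{3r/4}(P)$, $|x-y|\le Cr/M$ and $|P(X)-P(Y)|\le9\ell$. Since $|X-Y|\le C(|x-y|+|P(X)-P(Y)|)$, both points are interior. If $|x-y|<\delta\ell$ and $|Z|<\delta\ell$, then $|X-Y|\le C\delta\ell$, and the Lipschitz bound gives $\Phi\le C\delta\ell$. We fix $C_0$ so as to exclude this. Two cases remain:
\[\text{(i)}\quad|x-y|\ge\delta\ell;\qquad\qquad\text{(ii)}\quad|x-y|<\delta\ell\ \text{ and }\ |G'(Z)-1|=\tfrac12.\]

{\bf Step 2: The conditions at the maximum.} We have
\[Dv(X)=G'\,(DP(X)+\varOmega')+D\zeta,\qquad(1+\theta)Dv(Y)=G'\,(DP(Y)+\varOmega')+\theta DP(Y),\]
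and $D\zeta=O(\eta)DP(X)+O(\eta r)$. Thus $Dv(X)=g_Xn_X$ and $Dv(Y)=g_Yn_Y$, where
\begin{equation}\label{eq:grad}
\begin{aligned}
g_X&=G'+O(\eta),&\qquad n_X&=DP(X)+\varOmega'+O(\eta r),\\
g_Y&=\frac{G'+\theta}{1+\theta},&n_Y&=DP(Y)+\varOmega'+O(\eta r).
\end{aligned}
\end{equation}
Both $n_X$ and $n_Y$ equal $\xi_0+O(r)$. In particular $v$ is smooth near $X$ and $Y$. For any vectors $V,V'$,
\begin{multline}\label{eq:second}
D^2v(X)(V,V)-(1+\theta)D^2v(Y)(V',V')+\theta D^2P(V',V')\\
\le G''\dot Z^2+G'\big(D^2P(V,V)-D^2P(V',V')+D^2\varOmega(V-V',V-V')\big)+D^2\zeta(V,V),
\end{multline}
where $\dot Z=(DP(X)+\varOmega')\cdot V-(DP(Y)+\varOmega')\cdot V'$.

Take an orthonormal basis $e_1,\dots,e_N$, and set
\[V_0=\sqrt\eps\,F_\xi(X,n_X),\quad V_0'=\sqrt\eps\,F_\xi(Y,n_Y),\qquad V_j=S(X,n_X)e_j,\quad V_j'=S(Y,n_Y)e_j.\]
In case (i) we choose $e_1\in\xi_0^\perp$ so that $S(0,\xi_0)e_1$ is parallel to $x-y$, and we change the sign of $V_1'$. In both cases $\sum V_j\otimes V_j=A_\eps(X,n_X)$ and $\sum V_j'\otimes V_j'=A_\eps(Y,n_Y)$. We now sum \eqref{eq:second} over $j=0,\dots,N$.

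{\bf Step 3: The two sides.} Let $b_*=b_0(0,\xi_0)$. The equation for $v$ and homogeneity give
\[\sum D^2v(X)(V_j,V_j)=g_X^2f^2-g_Xb_*+O(r),\]
and similarly at $Y$. As $P$ is admissible, $\sum D^2P(V_j,V_j)$ and $\sum D^2P(V_j',V_j')$ both equal $f^2-b_*+O(r)$. By \eqref{eq:grad}, the left hand side of the sum is
\[f^2\Big(G'^2-\frac{(G'+\theta)^2}{1+\theta}+\theta\Big)+O(\eta)=\frac{f^2\theta}{1+\theta}\,(G'-1)^2+O(\eta).\]
It is at least $-C\eta$ in case (i), and at least $cM\eta-C\eta$ in case (ii).

On the right hand side, the terms in $D^2P$ add up to $O(r)$. For $j\ge1$ we have $n_X\cdot V_j=n_Y\cdot V_j'=0$, so $\dot Z=O(\eta r)$ by \eqref{eq:grad}. For $j=0$ we have $\dot Z=O(r\sqrt\eps)=O(\eta r)$. Hence the terms in $G''$ are at most $C\eta/\delta$. For every $j$ we have $DP(X)\cdot V_j=O(r)$, which gives $D^2\zeta(V_j,V_j)=O(\eta)$.

Next, $V_j-V_j'=O(r)$, except for $j=1$ in case (i). The corresponding terms in $D^2\varOmega$ are at most $CMr/\delta$. In the exceptional term, $V_1-V_1'=2S(0,\xi_0)e_1+O(r)$. There, $x-y$ is an eigenvector of $D^2\varOmega$ with eigenvalue $-M\eta/4$, so this term is at most $-cM\eta+CMr/\delta$.

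In both cases we arrive at
\[cM\eta\le\frac{C\eta}\delta+\frac{CMr}\delta.\]
Since $r\le\eta^4$, this is impossible if $C_1$ is large and $\eta\le\eta_\delta$.
\end{proof}

\subsection{The improvement step}

\begin{lemma}\label{lem:improve}
There are $\rho\in(0,\frac1{16}]$ and $\eta_0,\kappa_0,C>0$ with the following property. If \eqref{eq:flat} holds with $\eta\le\eta_0$ and $\eps\le\kappa_0r^2$, then there is an admissible $\tilde P$ such that
\[|v-\tilde P|\le\frac\eta2(\rho r)^2\ \text{ in }\cC_{\rho r}(\tilde P),\qquad|D\tilde P(0)-DP(0)|+|D^2\tilde P-D^2P|\le C\eta.\]
\end{lemma}

\begin{proof}
The constants $\rho$ and $C$ will come from interior estimates for the heat equation. With these fixed, suppose that the claim fails along a sequence with $\eta\to0$ and $\eps/r^2\to0$. We omit the index. Passing to a subsequence, we may assume that the base points and the polynomials converge. We identify $\xi_0^\perp$ with $\R^{N-1}$ by convergent rotations, and we let $A$ be the restriction of $A_0(0,\xi_0)$ to this space.

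In the coordinates $(y,t)=(x/r,P(X)/r^2)$, the set $\cC_{r/2}(P)$ contains $B_{1/3}\times(-\frac14,\frac14)$. There, $W=(v-P)/\ell$ satisfies $|W|\le1$ and $W(0,0)=0$.

{\bf Step 1: Test functions.} Let $\psi(y,t)$ range over a bounded set of $C^2$, and put $w=P+\ell\psi(x/r,P/r^2)$. Then $Dw=(1+\eta\psi_t)DP+\eta rD\psi$, and
\[D^2w=(1+\eta\psi_t)D^2P+\eta D^2\psi+\frac\eta r\big(D\psi_t\otimes DP+DP\otimes D\psi_t\big)+\frac\eta{r^2}\psi_{tt}\,DP\otimes DP.\]
Since $S(X,Dw)DP=O(\eta r)$ and $\eps=o(r^2)$, the last two terms contribute $o(\eta)$ to $\cQ_\eps[w]$. Using homogeneity, admissibility and $r\le\eta^4$, we find
\begin{equation}\label{eq:test}
\begin{aligned}
\cQ_\eps[w]&=(1+\eta\psi_t)f^2+\eta\tr(AD^2\psi)-(1+\eta\psi_t)^2f^2+o(\eta)\\
&=\eta\big(\tr(AD^2\psi)-f^2\psi_t+o(1)\big).
\end{aligned}
\end{equation}
The same holds for $\cQ_0[w]$. If $\psi$ touches $W$ from above, then $Dv=Dw\ne0$ at the contact point, and $\cQ_\eps[w]\ge0$ there. If it touches from below, then $\cQ_\eps[w]\le0$.

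{\bf Step 2: Compactness.} Fix $\delta\in(0,1)$ and $(y_0,t_0)\in B_{1/8}\times(-\frac18,\frac18)$. In the cylinder $\overline B_{1/8}(y_0)\times[t_0,t_0+\frac1{10}]$, compare $W$ with the two functions
\[W(y_0,t_0)\pm\big(C_2\delta+K|y-y_0|^2+K'(t-t_0)\big).\]
By Lemma \ref{lem:equi}, $W$ eventually lies between them on the bottom, if $C_2$ and $K=K(\delta)$ are large. Since $|W|\le1$, the same holds on the side and on the top for large $K$ and $K'$. If also $f^2K'\geq2K\tr A+1$, then Step 1 excludes an interior contact, and $W$ lies between them in the whole cylinder. This holds far enough along the sequence, uniformly in $(y_0,t_0)$.

As $\delta$ is arbitrary, a subsequence of $W$ converges locally uniformly in $B_{1/8}\times(-\frac18,\frac18)$ to a continuous function $W_\infty$. By \eqref{eq:test}, it is a viscosity solution, hence a smooth solution, of $f_\infty^2\partial_tW_\infty=\tr(A_\infty D^2W_\infty)$.

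{\bf Step 3: Conclusion.} Let $\psi_0=\tau t+q\cdot y+\frac12By\cdot y$ be the parabolic Taylor polynomial of $W_\infty$ at the origin. Its coefficients are bounded by a constant, and $f_\infty^2\tau=\tr(A_\infty B)$. Moreover $|W_\infty-\psi_0|\le C\rho^3\le\rho^2/4$ in $B_\rho\times(-2\rho^2,2\rho^2)$, for a fixed small $\rho$.

The function $\hat P=P+\ell\psi_0(x/r,P/r^2)$ is a quadratic polynomial, and $\cQ_0[\hat P](0)=o(\eta)$ by \eqref{eq:test}. So adding a term $o(\eta)|x|^2$ gives an admissible $\tilde P$. Since $|\tilde P-P|\le C\eta r^2$ in $\cC_r(P)$, the set $\cC_{\rho r}(\tilde P)$ eventually lies in $\{|y|<\rho,\ |t|<2\rho^2\}$. There $|v-\tilde P|\le\ell(\rho^2/4+o(1))$. So $\tilde P$ has the required properties, a contradiction.
\end{proof}

\section{Smooth convergence of the approximations}\label{sec:conv}

Let $v_p$ and $u$ be as in Theorem \ref{thm:conv}. By Lemma \ref{lem:visc}, $\cQ_0[u]=0$ in $\cR$.

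\subsection{Convergence of gradients and curvatures}
We use the following theorem of Savin \cite[Theorem 1.1]{Sa}. Let $\mathcal G(Y,q,X)$ be continuous and non-decreasing in the matrix $Y$, with $\mathcal G(0,0,X)=0$. Suppose that it is $C^2$ and uniformly elliptic for $|Y|,|q|\le\sigma$. Then there is $c_\sigma>0$ such that every viscosity solution of $\mathcal G(D^2w,Dw,X)=0$ in $B_1$ with $|w|\le c_\sigma$ satisfies $\|w\|_{C^2(B_{1/2})}\le\sigma$. The constant depends only on $N$, $\sigma$, the ellipticity constants and the $C^2$ bound.

\begin{proposition}\label{prop:C2}
As $p\searrow1$, uniformly on compact subsets of $\cR$ and for unit vectors $\tau,\tau'$ orthogonal to $Dv_p$,
\[Dv_p\to Du,\qquad(D^2v_p-D^2u)(\tau,\tau')\to0,\qquad\sqrt\eps\,D^2v_p(\tau,\cdot)\to0,\qquad\eps D^2v_p\to0.\]
\end{proposition}

\begin{proof}
{\bf Step 1: Down to the scale $\sqrt\eps$.} Let $X_0$ belong to a compact subset of $\cR$, and normalize $X_0=0$ and $v_p(0)=u(0)=0$. The second order Taylor polynomial $P_0$ of $u$ is $\Lambda$-admissible, with $\Lambda$ independent of $X_0$. Let $\eta$ be small and $r_0=\eta^4$. We have $|u-P_0|\le Cr_0^3\leq\frac12\eta r_0^2$ in $B_{r_0}$, so \eqref{eq:flat} holds for $(P_0,r_0,\eta)$ when $p$ is close to $1$.

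We apply Lemma \ref{lem:improve}, with $2\Lambda$ in place of $\Lambda$, at the scales $r_k=\rho^kr_0$ and with $\eta_k=2^{-k}\eta$. The condition $r_k\le\eta_k^4$ persists since $\rho\le\frac1{16}$, and the coefficients of the polynomials change by at most $C\eta$ in total. We stop when $\eps>\kappa_0r_k^2$ for the first time. This produces a radius $r\le\eta^4$ and a $2\Lambda$-admissible $P$ such that
\begin{equation}\label{eq:last}
|v_p-P|\le\eta r^2\ \text{ in }\cC_r(P),\qquad\|P-P_0\|_{C^2(B_1)}\le C\eta,\qquad\kappa:=\frac\eps{r^2}\in\Big[\kappa_0,\frac{\kappa_0}{\rho^2}\Big].
\end{equation}

{\bf Step 2: The elliptic scale.} Rotate so that $DP(0)=\lambda e_N$ with $\lambda>0$. On a ball $B_c$ of fixed radius, define
\[V(x,z)=r^{-2}v_p(rx,r^2z),\qquad\Pi(x,z)=r^{-2}P(rx,r^2z)=\lambda z+\tfrac12Bx\cdot x+O(r).\]
Then $|V-\Pi|\le\eta$. In these variables $\cQ_\eps$ becomes a quasilinear operator $\tilde\cQ$. Since $A_0\xi=0$, its symbol at the gradient $(V_x,V_z)$ is
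\[(\zeta',\zeta_N)\ \longmapsto\ A_0\Big(\zeta'-\zeta_N\frac{V_x}{V_z},\ \zeta'-\zeta_N\frac{V_x}{V_z}\Big)+\kappa\big(F_\xi\cdot(r\zeta',\zeta_N)\big)^2,\]
where $A_0$ and $F_\xi$ are evaluated at $X=(rx,r^2z)$ and $\xi=(rV_x,V_z)$. So, for gradients near $D\Pi$ and small $r$, the operator $\tilde\cQ$ is smooth and uniformly elliptic, with bounds independent of $r$ and $\kappa$. It does not depend on the value of $V$.

By admissibility, $\tilde\cQ[\Pi]=O(r)$ in every $C^k$ norm. The implicit function theorem for the Dirichlet problem in $B_c$ gives an exact solution $\Pi^*$ with $\|\Pi^*-\Pi\|_{C^4}\le Cr$. Multiply $\tilde\cQ$ by a cutoff function of the gradient that equals $1$ near $D\Pi$ and is supported in the range of ellipticity. Then $V$ is a viscosity solution of the resulting equation, and Savin's theorem applies to $V-\Pi^*$. Thus $\|V-\Pi\|_{C^2(B_{c/2})}=o(1)$, where $o(1)$ now refers to $\eta\to0$. At the origin this means
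\[V_x=o(1),\quad V_z=\lambda+o(1),\quad V_{xx}=B+o(1),\quad V_{xz}=o(1),\quad V_{zz}=o(1).\]
We have $Dv_p(0)=(rV_x,V_z)$, so a unit vector orthogonal to $Dv_p(0)$ has last component $o(r)$. The blocks of $D^2v_p(0)$ are $V_{xx}$, $V_{xz}/r$ and $V_{zz}/r^2$. As $r$ is comparable to $\sqrt\eps$ and $\eta$ is arbitrary, the four limits follow from \eqref{eq:last}.
\end{proof}

\subsection{Higher derivatives}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Near a point of $\cR$, choose coordinates with $u_z>0$. By Proposition \ref{prop:C2}, for $p$ close to $1$ the level sets of $v_p$ and $u$ are smooth graphs $z=h^p(x,t)$ and $z=h(x,t)$, with $(x,t)$ in a fixed box. Differentiating $v_p(x,h^p(x,t))=t$ and setting $\tau_i=(e_i,h^p_i)$, we find
\[h^p_{ij}=-h^p_t\,D^2v_p(\tau_i,\tau_j),\qquad h^p_{it}=-(h^p_t)^2D^2v_p(\tau_i,e_N),\qquad h^p_{tt}=-(h^p_t)^3D^2v_p(e_N,e_N).\]
For a function $f$, write $\cJ f=(f,Df,f_t,D^2f,\sqrt\eps\,Df_t,\eps f_{tt})$. Proposition \ref{prop:C2} says that
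\begin{equation}\label{eq:jet}
\cJ h^p\to(h,Dh,h_t,D^2h,0,0)\qquad\text{uniformly.}
\end{equation}
The vector $F_\xi(Dv_p)$ is the sum of $\cA e_N$ and a combination of the $\tau_i$. So, by \eqref{eq:hodo}, the equation $\cQ_\eps[v_p]=0$ takes the form
\begin{equation}\label{eq:hp}
\tr(aD^2h^p)-b+\frac1{h^p_t}+\frac{\eps h^p_{tt}}{(h^p_t)^2}=\sqrt\eps\,R(x,\cJ h^p,\sqrt\eps),
\end{equation}
with $R$ smooth.

For a constant matrix $a>0$ and a constant $c>0$, consider $\mathcal Lf=\tr(aD^2f)+c(\eps f_{tt}-f_t)$. Its symbol has modulus comparable to $|\xi|^2+\eps\sigma^2+|\sigma|$, where $\sigma$ is dual to $t$. The quotients of $\xi_i\xi_j$, $\sigma$, $\sqrt\eps\,\xi_i\sigma$ and $\eps\sigma^2$ by the symbol satisfy the hypotheses of the Marcinkiewicz multiplier theorem \cite[Chapter IV]{St}, uniformly in $\eps$. Hence, for $1<q<\infty$ and compactly supported $f$,
\[\|D^2f\|_q+\|f_t\|_q+\sqrt\eps\,\|Df_t\|_q+\eps\|f_{tt}\|_q\le C\|\mathcal Lf\|_q,\]
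with $C$ independent of $\eps$. Commutators with cutoff functions involve only $f$, $Df$ and $\sqrt\eps f_t$, and the last two interpolate between $f$ and $(D^2f,\eps f_{tt})$. So the usual localization \cite[Theorem 9.11]{GT} gives interior estimates
\begin{equation}\label{eq:Lq}
\|\cJ f\|_{L^q(Q')}\le C\big(\|\mathcal L'f\|_{L^q(Q)}+\|f\|_{L^q(Q)}\big),\qquad Q'\Subset Q,
\end{equation}
uniform in $\eps$. They hold for every operator $\mathcal L'$ that differs from $\mathcal L$ by small multiples of the last four entries of $\cJ f$ and bounded multiples of the first two.

Let $\partial^k$ be any derivative of order $k\ge1$ in $(x,t)$, and apply it to \eqref{eq:hp}. By \eqref{eq:jet}, on small boxes and for $p$ close to $1$, the function $f=\partial^kh^p$ solves $\mathcal L'f=g$ for such an operator. Here $g$ is a polynomial, with bounded coefficients, in the derivatives of $\cJ h^p$ of order less than $k$. The function $f$ itself is one of these derivatives. By induction on $k$, \eqref{eq:Lq} shows that for all $k$ and $q$ the functions $\partial^k\cJ h^p$ stay bounded in $L^q_{\rm loc}$ as $p\searrow1$. Therefore $h^p\to h$, and so $v_p\to u$, in $C^\infty_{\rm loc}$.
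\end{proof}

\subsection{The capacitary potentials}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The functions $v_p$ are locally Lipschitz in $\Omega^e$, uniformly as $p\searrow1$. This is \cite[Theorem 1.2]{DGX} when $\partial\Omega$ is smooth. In general it follows from the interior gradient estimate of \cite{GWZ1}, whose constant stays bounded as $p\searrow1$. By the compactness and uniqueness in \cite[Theorem 1.1]{CMS}, it follows that $v_p\to v$ locally uniformly. The limit satisfies \eqref{eq:weak} by \cite[\S8]{CMS}.

Now (b) follows from Theorem \ref{thm:partial} and (L3), and (c) is Theorem \ref{thm:conv}. Finally, the coarea formula and (b) give
\[\int_{\Omega^e\setminus\cR}|Dv|=\int_\R\mathcal H^{N-1}\big(\{v=t\}\setminus\cR\big)\,dt=0,\]
which completes the proof of (a).
\end{proof}

\section{Examples}\label{sec:ex}

\begin{example}[The exceptional times may be uncountable]
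Let $f$ be a smooth positive increasing function on $\R$ whose derivative vanishes exactly on a Cantor set $Z$. On $\R\times\mathbb S^{N-1}$ with the metric $dr^2+f(r)^2g_{\mathbb S^{N-1}}$, consider $u=(N-1)\log f(r)$. Since $\dv\partial_r=|Du|=\partial_ru$, the field $\partial_r$ calibrates $u$, and $u$ is a weak solution. Its level sets are smooth hypersurfaces and there are no jumps. But $Du=0$ on $Z\times\mathbb S^{N-1}$, so $\cT$ must contain the Cantor set $(N-1)\log f(Z)$.
\end{example}

\begin{example}[The hypotheses on the norm cannot be dropped]
For every norm $F$, with dual norm $F^\circ$, the flow starting from the unit Wulff shape is $v=(N-1)\log F^\circ$ \cite[\S9]{CMS}. If $F$ is crystalline, all level sets are polytopes, with edges of positive $\mathcal H^{N-2}$ measure. So Theorem \ref{thm:main} (b) fails at every positive time.
\end{example}

\begin{thebibliography}{GWZ2}

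\bibitem[BPP]{BPP} L. Benatti, A. Pluda and M. Pozzetta, Fine properties of nonlinear potentials and a unified perspective on monotonicity formulas, arXiv:2411.06462.

\bibitem[Bo]{Bo} E. Bombieri, Regularity theory for almost minimal currents, {\it Arch. Rational Mech. Anal.} {\bf 78} (1982), 99--130.

\bibitem[CMS]{CMS} E. Cabezas-Rivas, S. Moll and M. Solera, Weak solutions of anisotropic (and crystalline) inverse mean curvature flow as limits of $p$-capacitary potentials, arXiv:2404.01668.

\bibitem[Ca]{Ca} L. Caffarelli, A Harnack inequality approach to the regularity of free boundaries II, {\it Comm. Pure Appl. Math.} {\bf 42} (1989), 55--78.

\bibitem[CIL]{CIL} M. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, {\it Bull. Amer. Math. Soc.} {\bf 27} (1992), 1--67.

\bibitem[DGX]{DGX} F. Della Pietra, N. Gavitone and C. Xia, Motion of level sets by inverse anisotropic mean curvature, {\it Comm. Anal. Geom.} {\bf 31} (2023), 97--118.

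\bibitem[DM]{DM} G. De Philippis and F. Maggi, Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law, {\it Arch. Ration. Mech. Anal.} {\bf 216} (2015), 473--568.

\bibitem[DS]{DS} F. Duzaar and K. Steffen, Optimal interior and boundary regularity for almost minimizers to elliptic variational integrals, {\it J. Reine Angew. Math.} {\bf 546} (2002), 73--138.

\bibitem[GWZ1]{GWZ1} C. Gao, Y. Wei and R. Zhou, Asymptotic behaviour of the weak inverse anisotropic mean curvature flow, arXiv:2510.08168.

\bibitem[GWZ2]{GWZ2} C. Gao, Y. Wei and R. Zhou, Higher regularity of the inverse anisotropic mean curvature flow, arXiv:2607.02067.

\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, {\it Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[Gi]{Gi} E. Giusti, {\it Direct methods in the calculus of variations}, World Scientific, 2003.

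\bibitem[HW]{HW} B. Harvie and Y.-K. Wang, Quasi-spherical metrics and the static Minkowski inequality, arXiv:2403.06216.

\bibitem[He]{He} M. Heidusch, {\it Zur Regularit\"at des inversen mittleren Kr\"ummungsflusses}, PhD thesis, T\"ubingen, 2001.

\bibitem[HI1]{HI1} G. Huisken and T. Ilmanen, The inverse mean curvature flow and the Riemannian Penrose inequality, {\it J. Differential Geom.} {\bf 59} (2001), 353--437.

\bibitem[HI2]{HI2} G. Huisken and T. Ilmanen, Higher regularity of the inverse mean curvature flow, {\it J. Differential Geom.} {\bf 80} (2008), 433--451.

\bibitem[IL]{IL} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, {\it J. Differential Equations} {\bf 83} (1990), 26--78.

\bibitem[Ko]{Ko} N. Korevaar, Convex solutions to nonlinear elliptic and parabolic boundary value problems, {\it Indiana Univ. Math. J.} {\bf 32} (1983), 603--614.

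\bibitem[KN]{KN} B. Kotschwar and L. Ni, Local gradient estimates of $p$-harmonic functions, $1/H$-flow, and an entropy formula, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 42} (2009), 1--36.

\bibitem[LW]{LW} H. Li and Y. Wei, On inverse mean curvature flow in Schwarzschild space and Kottler space, {\it Calc. Var. Partial Differential Equations} {\bf 56} (2017), paper 62.

\bibitem[Ma]{Ma} P. Mattila, {\it Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[Mo]{Mo} R. Moser, The inverse mean curvature flow and $p$-harmonic functions, {\it J. Eur. Math. Soc.} {\bf 9} (2007), 77--83.

\bibitem[Sa]{Sa} O. Savin, Small perturbation solutions for elliptic equations, {\it Comm. Partial Differential Equations} {\bf 32} (2007), 557--578.

\bibitem[SSA]{SSA} R. Schoen, L. Simon and F. Almgren, Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals, {\it Acta Math.} {\bf 139} (1977), 217--265.

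\bibitem[SZ]{SZ} Y. Shi and J. Zhu, Regularity of inverse mean curvature flow in asymptotically hyperbolic manifolds with dimension 3, arXiv:1811.06158.

\bibitem[St]{St} E. Stein, {\it Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem[To]{To} P. Tolksdorf, Regularity for a more general class of quasilinear elliptic equations, {\it J. Differential Equations} {\bf 51} (1984), 126--150.

\bibitem[LWa]{LWa} L. Wang, On the regularity theory of fully nonlinear parabolic equations II, {\it Comm. Pure Appl. Math.} {\bf 45} (1992), 141--178.

\bibitem[YW]{YW} Y. Wang, Small perturbation solutions for parabolic equations, {\it Indiana Univ. Math. J.} {\bf 62} (2013), 671--697.

\end{thebibliography}

\end{document}
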